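# Supports of simple modules over rational Cherednik algebras of all complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the rational Cherednik algebra of $S_n$, Wilcox determined the supports of the simple modules in category $\mathcal O$ and described the layers of the support filtration by Hecke algebras. We treat both problems for every complex reflection group and every parameter. The support filtration on the Grothendieck group is cut out by explicit linear equations, and these determine the support of each simple module. In particular, finite-dimensionality can be read off from the character table. We also present each layer by generators and relations, with a closed formula for the Hecke parameters.

## 1. Introduction

Let $W\subset GL(\mathfrak h)$ be a finite complex reflection group with $\mathfrak h^W=0$, and let $c$ be any conjugation-invariant complex function on its reflections. The algebra $H=H_c(W,\mathfrak h)$ is generated by $W$, $\mathfrak h^*$ and the Dunkl operators
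$$y^W=\partial_y-\sum_s c_s\frac{\alpha_s(y)}{\alpha_s}(1-s),\qquad y\in\mathfrak h .$$
Its category $\mathcal O$ has standard, costandard and simple objects $\Delta(\chi)$, $\nabla(\chi)$, $L(\chi)$, for $\chi\in\operatorname{Irr}W$. We identify $\mathbb C\otimes K_0(\mathcal O)$ with the class functions on $W$ by $[\Delta(\chi)]\mapsto\chi$. Class functions are extended linearly to $\mathbb CW$.

A *parabolic subgroup* $P$ is the stabiliser of a point. Write $\mathfrak h=\mathfrak h^P\oplus\mathfrak h_P$ as a $P$-module, and put
$$z_P=\sum_{s\in P}c_s(1-s),\qquad \mathbf e(x)=\exp(2\pi ix).$$
The central element $z_P$ acts on $\chi\in\operatorname{Irr}P$ by a scalar $h_\chi$. Write $\mu\succ\lambda$ if $h_\mu-h_\lambda\in\mathbb Z_{>0}$.

### Previous results

*Supports.*

- Wilcox [W, Thm 1.6] found the support of every simple module for $S_n$. For $G(\ell,1,n)$, Shan and Vasserot [SV] described the support filtration, and Losev [L2] computed all supports.
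- For arbitrary $W$, Griffeth and Juteau [GJ] determined the support of $L(\mathrm{triv})$, extending work of Varagnolo–Vasserot and Etingof.
- For arbitrary $W$ and $\lambda$, Griffeth, Gusenbauer, Juteau and Lanini [GGJL] gave a necessary condition for finite-dimensionality.
- Exceptional groups have been treated individually. For Coxeter groups with equal parameters, the classification of finite-dimensional simple modules was completed in [LS] and [N]. For $G_4$ see [S].

*Layers.* Wilcox [W, Thm 1.8] showed that the layers for $S_n$ are module categories of algebras $\mathbb CS_q\otimes H_{\mathbf q}(S_p)$. Losev and Shelley-Abrahamson [LS] refined the support filtration by Harish-Chandra series. For general $W$, they identified each refined layer with modules over a quotient of a twisted group algebra, in which local monodromies satisfy polynomial equations. For Coxeter groups, they obtained presentations, proved that the twisting cocycle is trivial, and computed parameters type by type.

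### The support theorem

A *chain* of length $r\ge0$ is a tuple $\gamma=(g;b_1,\sigma_1;\dots;b_r,\sigma_r)$, with $g\in W$ and $\sigma_j\in\mathbb Q$, such that
$$0\ne b_j\in\mathfrak h_{W_{j-1}},\qquad g\,b_j=\mathbf e(\sigma_1+\dots+\sigma_j)\,b_j .$$
Here $W_0=W$, and $W_j$ is the stabiliser of $b_j$ in $W_{j-1}$. We say that $\gamma$ *ends at* $W_r$. The elements $g,z_{W_0},\dots,z_{W_r}$ commute. Put
$$\Theta_\gamma=g\;\mathbf e\big(\sigma_1z_{W_0}+\dots+\sigma_rz_{W_{r-1}}\big)\in\mathbb CW .$$

**Theorem A.** *Let $Z\subset\mathfrak h$ be a $W$-stable union of subspaces $\mathfrak h^P$. Let $\gamma$ run over the chains ending at subgroups $P$ with $\mathfrak h^P\not\subset Z$.*

1. *A class function $f$ is a linear combination of classes of simple modules supported on $Z$ if and only if $f(\Theta_\gamma)=0$ for all such $\gamma$.*
2. *$L(\lambda)$ is supported on $Z$ if and only if the row $(\lambda(\Theta_\gamma))_\gamma$ is a linear combination of the rows $(\mu(\Theta_\gamma))_\gamma$ with $\mu\succ\lambda$.*

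This is a finite test. The element $\Theta_\gamma$ depends only on $g$, the $W_j$ and the $\sigma_j\in|W|^{-1}\mathbb Z$. By Cayley–Hamilton for $\mathbf e(z_{W_j})$, it suffices to take $0\le\sigma_j<|W|$.

**Corollary.** *$L(\lambda)$ is finite-dimensional if and only if there are numbers $a_\mu$ such that*
$$\lambda(w)+\sum_{\mu\succ\lambda}a_\mu\,\zeta^{\,h_\mu-h_\lambda}\,\mu(w)=0\tag{1}$$
*for every $w\in W$ and every eigenvalue $\zeta$ of $w$ on $\mathfrak h$.*

The necessity of (1) comes from the familiar fact that the graded character of a finite-dimensional module has no poles (compare [BEG]). Its sufficiency is new. Theorem 4.1 below also determines the Harish-Chandra series of each $L(\lambda)$.

### The layer theorem

Fix a parabolic subgroup $P$. Put $V=\mathfrak h^P$, $N=N_W(P)$ and $\Gamma=N/P$. Let $V^\circ\subset V$ be the set of points with stabiliser $P$. The *layer* $\mathcal L_P$ is the category of modules in $\mathcal O$ supported on $WV$, modulo those supported on $W(V\setminus V^\circ)$.

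Let $A$ be the largest finite-dimensional quotient of $H_c(P,\mathfrak h_P)$. It exists by [W, Lemma 3.1], and need not be semisimple. The orbifold fundamental group $\tilde B$ of $[V^\circ/N]$ is an extension of $B=\pi_1(V^\circ/\Gamma)$ by $P$. Let $A*B$ be the quotient of $A\rtimes\tilde B$ identifying the two copies of $P$.

Let $D$ be one of the hyperplanes forming $V\setminus V^\circ$. Let $Q$ be its pointwise stabiliser in $W$, and let $v$ span $V\cap\mathfrak h_Q$. Put $d_D=|(N\cap Q)/P|$, and choose $\nu\in N\cap Q$ with $\nu v=\mathbf e(1/d_D)v$. Near a general point $b_0\in D$, define $T_D\in\tilde B$ as the action of $\nu$ followed by transport along the arc $b_0+\epsilon\,\mathbf e(\sigma)v$, with $\sigma$ decreasing from $1/d_D$ to $0$. Move $T_D$ to the base point along any path in $V^\circ$.

For $\lambda\in\operatorname{Irr}P$, the same construction with the stabiliser $N_\lambda$ in place of $N$ gives an integer $e_D$ and an element $S_D\in\pi_1(V^\circ/\Gamma_\lambda)$. Lemma 5.1 shows that $\lambda$ extends to a representation $\dot\lambda$ of $N_\lambda$.

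**Theorem B.**

1. *There are $a_{D,j}\in A$, determined by the corank-one pair $P\subset Q$ and the choice of $\nu$, such that $\mathcal L_P$ is equivalent to the category of finite-dimensional modules over*
$$\mathsf H_P=(A*B)\Big/\Big(T_D^{d_D}-\sum_{0\le j<d_D}a_{D,j}T_D^j\Big)_D .$$
*This algebra is a free left $A$-module of rank $|\Gamma|$.*

2. *Modulo the nilpotent ideal $\operatorname{rad}(A)\mathsf H_P$, it is Morita equivalent to the product of the algebras*
$$\mathsf H_\lambda=\mathbb C\pi_1(V^\circ/\Gamma_\lambda)\Big/\Big(\prod_{j=1}^{e_D}(S_D-u_{D,j})\Big)_D ,$$
*over the $N$-orbits of $\lambda\in\operatorname{Irr}P$ with $\dim L(\lambda)<\infty$.*

3. *Let $\psi=\lambda+\sum_{\mu\succ\lambda}a_\mu\mu$ be any solution of (1) for $(P,\mathfrak h_P)$. Let $\nu\in N_\lambda\cap Q$ act on $v$ by $\mathbf e(1/e_D)$. Then, for all $k\in\mathbb Z$,*
$$\sum_j u_{D,j}^k=\sum_{\chi\in\operatorname{Irr}Q}\langle\psi,\chi|_P\rangle\;\mathbf e\Big(\frac{k(h_\chi-h_\lambda)}{e_D}\Big)\operatorname{tr}\big(\nu^k\mid\operatorname{Hom}_P(\dot\lambda,\chi)\big).\tag{2}$$

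Beyond [LS], this gives presentations without a cocycle for all complex reflection groups, describes whole layers, and computes the parameters uniformly from finite group characters. Formula (2) determines the $a_{D,j}$ only modulo $\operatorname{rad}A$. Section 6 evaluates it for $G(\ell,1,n)$ and recovers Wilcox's equivalence.

*Borrowed ideas.* Section 3 adapts the reduction of traces of Konstein and Tyutin [KT], and differentiates graded traces as in [KMP]. Chains are modelled on the eigenvector filtrations of He and Nie [HN]. Section 5 uses extension in codimension one as in [W, L1], and induced modules as in [LS].

## 2. Twisted characters

We use the following facts.

**(F1)** [GGOR, §§2–3]. The category $\mathcal O$ has finite length and enough projectives, and projectives are free over $\mathbb C[\mathfrak h]$. The Euler element $\mathrm{eu}=\sum x_iy_i+z_W$ grades $H$, with $\deg\mathfrak h^*=1$ and $\deg\mathfrak h=-1$. It acts locally finitely on objects of $\mathcal O$. On $\Delta(\chi)=\mathbb C[\mathfrak h]\otimes\chi$ it acts by the degree plus $h_\chi$. The module $\nabla(\chi)$ is naturally the same graded space, and
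$$\operatorname{Hom}_H(M,\nabla(\chi))=\operatorname{Hom}_W(M/\mathfrak h^*M,\chi).$$
Both $\Delta(\chi)$ and $\nabla(\chi)$ contain $L(\chi)$ once. Their other composition factors are $L(\mu)$ with $\mu\succ\chi$.

**(F2)** [BE, Thm 2.3 and §3]. Let $b$ have stabiliser $P$. Inverting the $\alpha_s$ with $s\notin P$, or completing at $b$, turns an $H$-module into an $H_c(P,\mathfrak h)$-module by the rule
$$y^W=y^P-\sum_{s\notin P}c_s\frac{\alpha_s(y)}{\alpha_s}(1-s).\tag{3}$$
A module over the completed algebra that is finite over the completed local ring is canonically the completion of $\mathbb C[\mathfrak h^P]\otimes M'$, with $M'\in\mathcal O_c(P,\mathfrak h_P)$. This defines an exact functor $\operatorname{Res}_b:M\mapsto M'$. It has an exact right adjoint $\operatorname{Ind}_b$.

On Grothendieck groups these functors are restriction and induction of characters, and we also index them by $P$. Supports are unions of subspaces $\mathfrak h^P$, and $\mathfrak h^P\subset\operatorname{Supp}M$ exactly when $\operatorname{Res}_PM\neq0$.

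Mackey's formula for finite groups therefore gives
$$[\operatorname{Res}_P\operatorname{Ind}_{P'}M]=\sum_{w\in P\backslash W/P'}\big[\operatorname{Ind}^{P}_{P\cap{}^wP'}\operatorname{Res}^{{}^wP'}_{P\cap{}^wP'}{}^wM\big].\tag{4}$$

Our induction requires cosets. Let $\phi\in GL(\mathfrak h)$ have finite order, normalise $W$ and preserve $c$. A *$\phi$-module* is a pair $(M,F)$, where $M\in\mathcal O$ and $F$ is a linear automorphism of $M$ with $Fa=\phi(a)F$ for $a\in H$. An element $g=w\phi$ acts on $M$ as $g_M=wF$.

Let $K_\phi$ be the complex vector space generated by classes $[M,F]$, subject to additivity in exact sequences and to $[M,aF]=a[M,F]$ for $a\in\mathbb C^\times$.

Let $C(W\phi)$ be the space of functions on $W\phi$ invariant under $W$-conjugation, with its usual Hermitian product. For each $\phi$-stable $\chi\in\operatorname{Irr}W$, choose an intertwiner $F_\chi$ of finite order. The functions $\tilde\chi(w\phi)=\operatorname{tr}(wF_\chi)$ form an orthonormal basis of $C(W\phi)$. The operator $F_\chi$ makes $\Delta(\chi)$, $\nabla(\chi)$ and $L(\chi)$ into $\phi$-modules. Define
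$$\operatorname{ch}_M(g)=\sum_i(-1)^i\operatorname{tr}\big(g_M\mid\operatorname{Tor}_i^{\mathbb C[\mathfrak h]}(M,\mathbb C_0)\big),\qquad \psi_\chi=\operatorname{ch}_{L(\chi)} .$$

**Lemma 2.1.** *The map $\operatorname{ch}:K_\phi\to C(W\phi)$ is an isomorphism, and $\psi_\chi\in\tilde\chi+\sum_{\mu\succ\chi}\mathbb C\tilde\mu$. Graded traces are given by*
$$\sum_h t^h\operatorname{tr}(g_M\mid M_h)=\frac{\operatorname{ch}_M(g\,t^{z_W})}{\det(1-tg\mid\mathfrak h^*)},\tag{5}$$
*where $M_h$ is the generalised $h$-eigenspace of $\mathrm{eu}$.*

*Proof.* A simple $\phi$-module is semisimple over $H$, and $F$ permutes its isotypic components cyclically. If there are $k>1$ components, then $(M,F)\cong(M,\mathbf e(1/k)F)$, so the class is zero. Otherwise the module is $(L(\chi),aF_\chi)$ for some $\chi$ and $a$.

By the triangularity in (F1), the $\phi$-stable standard modules span $K_\phi$. Their characters are the $\tilde\chi$, which proves the first two assertions. Formula (5) is linear in $[M,F]$ and holds for standard modules. ∎

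**Lemma 2.2.** *Let $\mathcal S\subset\mathcal O$ be a $\phi$-stable Serre subcategory. Let $C_{\mathcal S}$ be the span of the $\psi_\chi$ with $L(\chi)\in\mathcal S$. Then $C_{\mathcal S}^\perp$ is the span of the characters of the $\phi$-modules $(\Pi,F)$ with $\Pi$ projective in $\mathcal O$ and $\operatorname{Hom}(\Pi,\mathcal S)=0$.*

*Proof.* For projective $\Pi$, and for $(M,F')$ with $F'$ of finite order, consider the identity
$$\langle\operatorname{ch}_\Pi,\operatorname{ch}_M\rangle=\operatorname{tr}\big(\varphi\mapsto F'^{-1}\varphi F\mid\operatorname{Hom}_H(\Pi,M)\big).$$
Both sides are additive in $M$. Both are multiplied by $\bar\omega$ when $F'$ is multiplied by a root of unity $\omega$. By (5), $\operatorname{ch}_{\nabla(\chi)}=\tilde\chi$, so (F1) proves the identity for $\nabla(\chi)$. The triangularity argument of Lemma 2.1 then proves it for every $\phi$-stable $L(\chi)$.

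Hence the characters in question lie in $C_{\mathcal S}^\perp$. Also $F_\chi$ lifts to the projective cover of $L(\chi)$, and the characters of these covers form the basis dual to $(\psi_\chi)$. So they span $C_{\mathcal S}^\perp$. ∎

Now suppose $g\in W\phi$ and $gb=\mathbf e(\sigma)b$ with $b\ne0$. The operator $\Phi=g_M\,\mathbf e(\sigma\,\mathrm{eu})$ is semilinear for the automorphism of $H$ defined by $\mathbf e(-\sigma)g\in GL(\mathfrak h)$. This linear map fixes $b$, so $\Phi$ acts on $\operatorname{Res}_bM$. The result is a $\phi'$-module for $W_b$, where $\phi'$ is the restriction of $\mathbf e(-\sigma)g$ to $\mathfrak h_{W_b}$.

**Lemma 2.3.** *The induced map $R=R_{g,b,\sigma}:C(W\phi)\to C(W_b\phi')$ is*
$$(Rf)(u\phi')=f\big(ug\,\mathbf e(\sigma z_W)\big),\qquad u\in W_b .$$

*Proof.* It suffices to consider $\Delta(\chi)$. Its restriction is free over $\mathbb C[\mathfrak h_{W_b}]$, with fibre at $0$ equal to the fibre $\chi$ of $\Delta(\chi)$ at $b$. On this fibre $u\Phi$ has trace $\mathbf e(\sigma h_\chi)\tilde\chi(ug)$. ∎

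## 3. Characters without poles

**Proposition 3.1.** *Let $f=\sum m_\chi\psi_\chi\in C(W\phi)$. Suppose that $f(g\,\mathbf e(\sigma z_W))=0$ whenever $g\in W\phi$ and $\mathbf e(\sigma)$ is an eigenvalue of $g$ on $\mathfrak h$. Then $m_\chi=0$ for every infinite-dimensional $L(\chi)$.*

*Proof.* Replacing $\sigma$ by $\sigma+k$, for all $k\in\mathbb Z$, separates the classes of the $h_\chi$ modulo $\mathbb Z$. So we may assume that all relevant $h_\chi$ lie in one class $h+\mathbb Z$. For $a\in H$ with degree zero part $a_0$, and $g\in W\phi$, put
$$\operatorname{Tr}(ag)=\sum_\chi m_\chi\sum_{k\in\mathbb Z}t^k\operatorname{tr}\big(a_0g\mid L(\chi)_{h+k}\big)\in\mathbb C((t)).$$
We show that these series are Laurent polynomials of uniformly bounded degree.

**Step 1: each $\operatorname{Tr}(g)$ is a Laurent polynomial.** By (5),
$$\operatorname{Tr}(g)=\frac{n_g(t)}{\det(1-tg\mid\mathfrak h^*)},\qquad n_g(t)=t^{-h}f(g\,t^{z_W})\in\mathbb C[t^{\pm1}].$$
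Fix $t_0\in\mathbb C^\times$, and put $d(g)=\dim\ker(g-t_0\mid\mathfrak h)$. The denominator vanishes to order $d(g)$ at $t_0$. By hypothesis, $n_g(t_0)=0$ whenever $d(g)>0$.

Applying $t\partial_t+h$ inserts a factor $z_W$. So $(t\partial_t+h)^jn_g$ is a linear combination of functions $n_{wg}$, where $w$ is a product of at most $j$ reflections. For such $w$ we have $d(wg)\ge d(g)-j$. Hence $n_g$ vanishes to order at least $d(g)$ at $t_0$.

**Step 2: rationality, and a bound at infinity.** Filter $H$ by giving $W$ degree $0$ and $\mathfrak h\oplus\mathfrak h^*$ degree $1$. Then $H_{\le k}\phi$ is spanned by the elements $ag$, where $a$ is a word of length at most $k$ in eigenvectors of $g$ lying in $\mathfrak h$ or $\mathfrak h^*$. Reordering a word of length $k$ changes it by an element of $H_{\le k-2}$.

Let $v$ be such an eigenvector, with eigenvalue $\eta$ and Euler degree $\pm1$. Cyclicity of the trace gives $\operatorname{Tr}(vag)=\eta t^{\pm1}\operatorname{Tr}(avg)$. Hence
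$$\operatorname{Tr}(vag)=\frac{\eta t^{\pm1}}{1-\eta t^{\pm1}}\operatorname{Tr}([a,v]g).\tag{6}$$
The coefficient is regular at $t=\infty$. By induction on length, all values of $\operatorname{Tr}$ are rational functions. They are all $O(t^{k_0})$ at infinity, where $k_0$ bounds the degrees of the finitely many $\operatorname{Tr}(g)$.

**Step 3: there is no pole at $t_0\in\mathbb C^\times$.** We prove this for $\operatorname{Tr}(ag)$ by induction on the length $k$ of $a$, and then on $d(g)$. Step 1 is the case $k=0$.

Let $U=\ker(g-t_0)\subset\mathfrak h$, and let $U^*\subset\mathfrak h^*$ be the dual eigenspace. By induction, the polar part of $\operatorname{Tr}(ag)$ at $t_0$ does not depend on the order of the letters of $a$. By (6), it vanishes if some letter lies outside $U\oplus U^*$. The remaining polar parts define a linear map $\rho$ on $S^k(U\oplus U^*)$. We must show that $\rho=0$.

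We first claim that
$$\alpha_s|_U\ne0\ \Longrightarrow\ d(sg)<d(g).\tag{7}$$
Use a Hermitian form invariant under the finite group $\langle W,\phi\rangle$. If $sgv=t_0v$, then $(g-t_0)v=(1-s)gv$. The left side lies in $U^\perp$. The right side lies on the root line of $s$, which is not contained in $U^\perp$. So both vanish, and $v\in U\cap\ker\alpha_s$. This proves (7).

For $x\in U^*$ and $y\in U$, the element $xy$ has Euler degree zero and commutes with $g$. Therefore
$$\operatorname{Tr}([xy,a]g)=0 .$$
Expand this commutator for a word $a$ of length $k$ in $U$ and $U^*$. For $y'\in U$ and $x'\in U^*$, the bracket $[y',x']$ is $\langle x',y'\rangle$ plus a combination of reflections $s$ with $\alpha_s|_U\ne0$. The reflection terms give words of length $k$ followed by $sg$. Their traces are regular at $t_0$, by (7) and induction. The scalar terms give the natural action of $\mathfrak{gl}(U)$ on $S^k(U\oplus U^*)$.

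Thus $\rho$ kills $\mathfrak{gl}(U)\cdot S^k(U\oplus U^*)$. By complete reducibility, it remains to consider the invariants. They vanish for odd $k$. For $k=2j$ they are spanned by $(\sum x_iy_i)^j$, the sum running over dual bases of $U^*$ and $U$.

The element $\mathrm{eu}^j$ differs from this power by shorter terms and by words with a letter outside $U\oplus U^*$. So the remaining polar part is that of
$$\operatorname{Tr}(\mathrm{eu}^jg)=(t\partial_t+h)^j\operatorname{Tr}(g),$$
which is zero by Step 1.

**Step 4.** Every value of $\operatorname{Tr}$ is now a Laurent polynomial of degree at most $k_0$. Let $L(\chi)$ be infinite-dimensional, and choose $k>k_0$ with $L(\chi)_{h+k}\ne0$.

The $L(\mu)$ are pairwise non-isomorphic simple modules with endomorphism ring $\mathbb C$. By Jacobson density, some $a\in H$ acts as $F_\chi^{-1}$ on $L(\chi)_{h+k}$ and as zero on $L(\mu)_{h+k}$ for $\mu\ne\chi$. The coefficient of $t^k$ in $\operatorname{Tr}(a\phi)$ is then $m_\chi\dim L(\chi)_{h+k}$. Hence $m_\chi=0$. ∎

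## 4. Proof of Theorem A

We prove a finer statement. Consider pairs $(P,\mu)$, with $P$ parabolic and $\mu\in\operatorname{Irr}P$. Put $(P',\mu')<(P,\mu)$ if $P'\subsetneq P$, or if $P'=P$ and $\mu'\prec\mu$.

Let $\mathcal X$ be a downward closed set of pairs, stable under $W$ and $\phi$. Let $\mathcal O_{\mathcal X}$ be the Serre subcategory of modules $M$ with
$$[\operatorname{Res}_PM:L(\mu)]=0\quad\text{for all }(P,\mu)\in\mathcal X .$$
Let $C_{\mathcal X}\subset C(W\phi)$ be the corresponding subspace, as in Lemma 2.2. Chains for $W\phi$ are defined as before, with $g\in W\phi$. Write $\varepsilon_\mu\in\mathbb CP$ for the central idempotent of $\mu$.

**Theorem 4.1.** *A function $f\in C(W\phi)$ lies in $C_{\mathcal X}$ if and only if*
$$f(\varepsilon_\mu\Theta_\gamma)=0\quad\text{for all }(P,\mu)\in\mathcal X\text{ and all chains }\gamma\text{ ending at }P.\tag{8}$$

*Proof.* We induct on $|W|$, for all $\phi$ and $\mathcal X$ at once. Let $R=R_{g,b,\sigma}$ be as in Lemma 2.3. Let $\mathcal X'$ consist of the pairs in $\mathcal X$ with $P\subset W_b$.

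By (F2), $\operatorname{Res}_b$ maps $\mathcal O_{\mathcal X}$ to $\mathcal O_{\mathcal X'}$. Also $\operatorname{Ind}_b$ maps $\mathcal O_{\mathcal X'}$ to $\mathcal O_{\mathcal X}$. To see this, apply (4) with $P'=W_b$ and $(P,\mu)\in\mathcal X$. The terms with $P\cap{}^wW_b\ne P$ vanish because $\mathcal X$ is downward closed. The other terms do not contain $L(\mu)$.

By adjunction, $\operatorname{Res}_b$ takes a projective with no nonzero maps to $\mathcal O_{\mathcal X}$ to a projective with no nonzero maps to $\mathcal O_{\mathcal X'}$. Using Lemma 2.2, we obtain
$$R\,C_{\mathcal X}\subset C_{\mathcal X'},\qquad R\,C_{\mathcal X}^\perp\subset C_{\mathcal X'}^\perp.\tag{9}$$

A chain $\gamma'=(u\phi';b_2,\sigma_2;\dots)$ for $W_b\phi'$ gives a chain $\gamma=(ug;b,\sigma;b_2,\sigma_2;\dots)$ for $W\phi$ with the same end. Every chain of positive length arises in this way from some $R$. By Lemma 2.3,
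$$(Rf)(\varepsilon_\mu\Theta_{\gamma'})=f(\varepsilon_\mu\Theta_\gamma).$$
By induction, the equations (8) for chains of positive length therefore say:

(a) $Rf\in C_{\mathcal X'}$ for every $R$.

The equations for chains of length zero say that $f$ involves no $\tilde\mu$ with $(W,\mu)\in\mathcal X$. By triangularity and downward closure, this is equivalent to:

(b) $f$ involves no $\psi_\mu$ with $(W,\mu)\in\mathcal X$.

Every $f\in C_{\mathcal X}$ satisfies (a) and (b). Conversely, let $f$ satisfy them. Subtracting its orthogonal projection to $C_{\mathcal X}$, we may assume $f\in C_{\mathcal X}^\perp$. By (a) and (9), every $Rf$ lies in $C_{\mathcal X'}\cap C_{\mathcal X'}^\perp=0$.

So $f$ satisfies the hypothesis of Proposition 3.1. Thus $f$ is a combination of characters $\psi_\chi$ with $L(\chi)$ finite-dimensional. Such modules restrict to zero on all proper parabolic subgroups, so (b) gives $f\in C_{\mathcal X}$. Hence $f=0$. This argument also covers the base case $W=1$, where there are no maps $R$. ∎

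*Proof of Theorem A and the Corollary.* Take $\phi=1$ and $\mathcal X=\{(P,\mu):\mathfrak h^P\not\subset Z\}$. Then $\mathcal O_{\mathcal X}$ consists of the modules supported on $Z$. If $\gamma$ ends at $P$ and $u\in P$, then $u\Theta_\gamma$ comes from another chain ending at $P$. Since $\sum_\mu\varepsilon_\mu=1$, the idempotents can be dropped from (8). This proves part 1.

By triangularity, a function of the form $\lambda+\sum_{\mu\succ\lambda}a_\mu\mu$ has coefficient $1$ at $\psi_\lambda$, and $\psi_\lambda$ itself has this form. So $C_{\mathcal X}$ contains such a function exactly when $L(\lambda)\in\mathcal O_{\mathcal X}$. This proves part 2.

Equation (1) says that such a function vanishes on $\Theta_\gamma$ for all chains of length one. It is necessary for finite-dimensionality by part 1 with $Z=\{0\}$, and sufficient by Proposition 3.1. ∎

The same row test decides whether $L(\lambda)\in\mathcal O_{\mathcal X}$ for every $\mathcal X$. It therefore finds the minimal pairs $(P,\mu)$ with $[\operatorname{Res}_PL(\lambda):L(\mu)]\ne0$, that is, the Harish-Chandra series of $L(\lambda)$.

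## 5. Proof of Theorem B

**Lemma 5.1.** *Every $\lambda\in\operatorname{Irr}P$ extends to its stabiliser in $G=N_{GL(\mathfrak h_P)}(P)$, and hence to $N_\lambda$.*

*Proof.* Decompose $P$ into irreducible factors. Then $G_\lambda$ is a product of wreath products of the corresponding stabilisers, so we may assume that $P$ is irreducible.

Extending the central character of $\lambda$ to $\mathbb C^\times$ gives a $G_\lambda$-stable extension of $\lambda$ to $\mathbb C^\times P$. Unless $P=G(3,3,3)$, the group $G/\mathbb C^\times P$ is cyclic or $S_3$. This result of Broué, Malle and Michel is recalled in [MM, §3]. Subgroups of these groups have trivial Schur multiplier, so $\lambda$ extends.

For $P=G(3,3,3)$, put $U=\mathfrak h_P$. The irreducible representations are $1$, $U$, $U^*$, their twists by $\det$, and four two-dimensional ones, each occurring once in $U\otimes U^*$. So $\lambda$ occurs with multiplicity one in a representation of $GL(U)$. Its isotypic component there is the required extension. ∎

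### Step 1: localisation

Let $\delta$ be an $N$-invariant power of $\prod_{s\notin P}\alpha_s$. We use étale base change along $W\times_N\{\delta\neq0\}\to\mathfrak h$; see [W, Prop. 2.3] and [BE, §3.7]. It gives an exact functor $\operatorname{Loc}M=M[\delta^{-1}]$ to $N$-equivariant $H_c(P,\mathfrak h)[\delta^{-1}]$-modules on which the two actions of $P$ agree. Its right adjoint is
$$JE=\mathbb CW\otimes_{\mathbb CN}E=\bigoplus_{w\in W/N}wE .$$
The Dunkl operators are related by (3), so the Euler elements agree. Note that $H_c(P,\mathfrak h)=H_c(P,\mathfrak h_P)\otimes\mathcal D(V)$.

Let $M\in\mathcal O$ be supported on $WV$. Since $WV\cap\{\delta\ne0\}=V^\circ$, the module $\operatorname{Loc}M$ is a vector bundle with flat connection on $V^\circ$. Its fibres are the $A$-modules $\operatorname{Res}_bM$.

The connection has regular singularities. Indeed, filtering by powers of $\mathfrak h_P^*$ reduces this to $\operatorname{Loc}M/\mathfrak h_P^*\operatorname{Loc}M$. That quotient is right exact in $M\in\mathcal O$, and for standard modules it is logarithmic by (3).

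By the Riemann–Hilbert correspondence [D], such equivariant regular connections $E$ are the finite-dimensional $A*B$-modules. They satisfy $\operatorname{Loc}JE=E$, since $\delta$ vanishes on $wV$ for $w\notin N$.

The resulting exact functor $\mathcal L_P\to(A*B)\text{-mod}$ kills no nonzero object, so it is faithful. It is also full. A map $\operatorname{Loc}M\to\operatorname{Loc}M'$ gives a map $M\to J\operatorname{Loc}M'$, and the sum of the images of $M$ and $M'$ there is isomorphic to $M'$ in $\mathcal L_P$.

The essential image is closed under subobjects, since $E\subset\operatorname{Loc}M$ is the localisation of the preimage of $JE$ in $M$. So it is closed under subquotients and finite sums. It has a generator, coming from the largest quotient supported on $WV$ of a projective generator of $\mathcal O$. Let $\mathsf H'$ be the finite-dimensional quotient of $A*B$ acting faithfully on this generator. Then
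$$\mathcal L_P\simeq\mathsf H'\text{-mod}.$$

### Step 2: freeness

By (4), induction takes $A$-modules to modules supported on $WV$, and
$$[\operatorname{Res}_P\operatorname{Ind}_PL]=\sum_{w\in\Gamma}[{}^wL].$$
The adjunction in (F2) descends to $\mathcal L_P$, where it identifies $\operatorname{Ind}$ with $\operatorname{Hom}_A(\mathsf H',-)$. This functor is therefore exact, so $\mathsf H'$ is a projective left $A$-module. Moreover $\dim\operatorname{Hom}_A(\mathsf H',L)=|\Gamma|\dim L$ for each simple $L$. Hence $\mathsf H'$ is free of rank $|\Gamma|$.

### Step 3: corank one

Suppose $\dim V=1$. Put $T=T_D$ and $d=|\Gamma|$, so that $A*B=\bigoplus_{j\in\mathbb Z}AT^j$.

Let $A_o$ be the product of one $T$-orbit of simple factors of $A/\operatorname{rad}A$. Work in the quotient algebra $A_o\otimes_A\mathsf H'$. For each $j\ge0$, the set
$$\Big\{a\in A_o: aT^j\in\sum_{0\le i<j}A_oT^i\Big\}$$
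is a $T$-stable two-sided ideal, so it is $0$ or $A_o$. At the first $j$ where it is nonzero, the elements $1,\dots,T^{j-1}$ form an $A_o$-basis. By Step 2, $j=d$.

By Nakayama's lemma and dimension, $1,\dots,T^{d-1}$ is an $A$-basis of $\mathsf H'$. Write $T^d=\sum_{j<d}a_jT^j$. The coefficient $a_0$ is invertible, because $T,\dots,T^d$ is also a basis. So the quotient of $A*B$ by this single relation is spanned by $1,\dots,T^{d-1}$, and equals $\mathsf H'$.

In general, we define the $a_{D,j}$ by applying this to $P\subset Q$ acting on $\mathfrak h_Q$.

### Step 4: the corank-one relations are necessary and sufficient

Let $E$ be a finite-dimensional $A*B$-module, viewed as a regular connection. For each $D$, fix $b_0\in D$ with stabiliser $Q$. Let $\mathcal R$ be the completion of $\mathbb C[\mathfrak h]$ at $b_0$, and let a hat denote $\mathcal R\otimes_{\mathbb C[\mathfrak h]}-$. Write $\operatorname{Loc}_Q$ and $J_Q$ for the functors of Step 1 for $Q$ acting on $\mathfrak h$.

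Let $E_D$ be the regular $(N\cap Q)$-equivariant connection of $A$-modules on $V\setminus D$ with the same monodromy as $E$ near $b_0$. By Step 3, $E$ satisfies the relation at $D$ exactly when $E_D=\operatorname{Loc}_QM_D$ for some $M_D\in\mathcal O_c(Q,\mathfrak h)$ supported on $QV$.

For regular connections along a smooth divisor, morphisms of formal germs are the same as morphisms of local monodromy representations. Hence $\widehat E\cong\widehat{E_D}$.

By (3), the operators $y^Q$ on $\widehat{JE}$ mix the summands $\widehat{wE}$ and $\widehat{swE}$ only for reflections $s\in Q$, and do so by the formula defining $J_Q$. Projection to the summands with $w\in QN$ is therefore a map of modules over the completion of $H_c(Q,\mathfrak h)$:
$$\pi_D:\widehat{JE}\longrightarrow\widehat{J_QE_D}.$$

*Necessity.* Suppose $E=\operatorname{Loc}M$. The image of $\widehat M$ under $\pi_D$ is finite over $\mathcal R$. By (F2), it is $\widehat{M_D}$ for some $M_D\in\mathcal O_c(Q,\mathfrak h)$, supported on $QV$. Inverting $\delta$ and comparing monodromy gives $\operatorname{Loc}_QM_D\cong E_D$.

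*Sufficiency.* Suppose all the $M_D$ exist. Replace each by its image in $J_QE_D$, and define
$$M=\{m\in JE:\ \pi_D(wm)\in\widehat{M_D}\ \text{ for all }w\in W\text{ and all }D\}.$$
This is an $H$-submodule by (3), because $\alpha_s$ is invertible in $\mathcal R$ for $s\notin Q$. The quotient $J_QE_D/M_D$ is supported on $D$, where $\delta$ vanishes. So each element of the summand $E\subset JE$ lies in $M$ after multiplication by a power of $\delta$. Thus $\operatorname{Loc}M=E$.

Let $E_0$ be the projection of $M$ to $E$, and embed $E$ in a free module $\mathbb C[V^\circ]^r$. For each $D$, the image of $E_0$ in $\widehat E$ lies in a finite module over the completed local ring of $V$ at $b_0$. So the coordinates of elements of $E_0$ have bounded pole order along every $D$. Hence $E_0\subset(\delta|_V)^{-k}\mathbb C[V]^r$ for some $k$.

It follows that $M\subset\bigoplus_w wE_0$ is finite over $\mathbb C[\mathfrak h]$. The Euler vector field acts locally finitely on a regular connection on $V^\circ$ [W, Lemma 3.2]. So $\mathrm{eu}$ acts locally finitely on $M$, and $M\in\mathcal O$.

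We have shown that $\mathsf H_P$ and $\mathsf H'$ have the same finite-dimensional modules.

### Step 5: parts 1 and 2

Let $L=L(\lambda)$ be a simple $A$-module. The extension $\dot\lambda$ defines an action of $N_\lambda$ on $L$. By Clifford theory, the functors $E\mapsto\operatorname{Hom}_A(L,E)$ give a Morita equivalence between $(A/\operatorname{rad}A)*B$ and the product, over orbits, of the group algebras $\mathbb C\pi_1(V^\circ/\Gamma_\lambda)$.

In corank one, put $e=e_D$. The algebra $A_o\otimes_A\mathsf H'$ is then a matrix algebra of size $(d/e)\dim L$ over $\mathbb C[S_D^{\pm1}]/(\rho_D)$, for a polynomial $\rho_D$ with nonzero roots. By Step 2, its dimension is $d\cdot(d/e)(\dim L)^2$. So $\deg\rho_D=e$. Let the $u_{D,j}$ be its roots.

In general, the relation for $(D,{}^wL)$, with $w\in N$, is conjugate to the relation for $(w^{-1}D,L)$. This proves part 2.

We next show that $\mathsf H_\lambda$ is finite-dimensional. For each $\Gamma_\lambda$-orbit of hyperplanes $D=\ker\alpha_D$, take the winding number of the invariant polynomial $\prod\alpha_D^{|\Gamma|}$. These give characters of $\pi_1(V^\circ/\Gamma_\lambda)$ that rescale the $S_D$ independently on each orbit. So we may assume that the relations with $e_D=1$ read $S_D=1$.

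Let $\Gamma'\subset\Gamma_\lambda$ be the subgroup generated by reflections of $V$. The image of $\mathbb C\pi_1(V^\circ/\Gamma')$ in $\mathsf H_\lambda$ is now a quotient of a Broué–Malle–Rouquier Hecke algebra of $\Gamma'$. Such an algebra has dimension $|\Gamma'|$ by [E]. Finitely many translates of this image span $\mathsf H_\lambda$.

Since $\operatorname{rad}A$ is nilpotent, $\mathsf H_P$ is finite-dimensional too. By Step 4, $\mathsf H_P=\mathsf H'$. This proves part 1.

### Step 6: the parameters

We may take $W=Q$ and $V=\mathbb Cv$. Let $\nu$ be as in part 3, and put $\sigma=k/e$.

The module $\operatorname{Hom}_A(\mathsf H',L)=\operatorname{Res}_v\operatorname{Ind}_vL$ is killed by $\operatorname{rad}A$. Under the Morita equivalence it corresponds to the dual of $\mathbb C[S_D]/(\rho_D)$. Hence $\sum_ju_{D,j}^k$ is the trace of $S_D^k$ on $\operatorname{Hom}_A(L,\operatorname{Res}_v\operatorname{Ind}_vL)$.

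On a localised module, $\mathrm{eu}=\xi+\mathrm{eu}_P$, where $\xi$ is the Euler vector field of $V$ and $\mathrm{eu}_P\in A$. The operator $\mathbf e(\xi/e)$ is parallel transport along a circular arc. So $\nu\,\mathbf e(\xi/e)$ acts on the fibre at $v$ as the monodromy operator defining $S_D$.

Therefore $\Phi=\nu^k\mathbf e(\sigma\,\mathrm{eu})$ acts on the $L$-isotypic part of the fibre as
$$\nu^k\mathbf e(\sigma\,\mathrm{eu}_P)\otimes S_D^k .$$
Now apply $R=R_{\nu^k,v,\sigma}$, and take the coefficient of the basis function $u\phi'\mapsto\dot\lambda(u\nu^k)$.

- For $R[\operatorname{Ind}L]$, this coefficient is $\mathbf e(\sigma h_\lambda)\sum_ju_{D,j}^k$. The other conjugates of $L$ have the same lowest Euler eigenvalue, so by triangularity they contribute nothing.
- For $R[\operatorname{Ind}L(\mu)]$, with $L(\mu)$ finite-dimensional and $\mu\succ\lambda$, the coefficient is zero, again by triangularity.

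By Proposition 3.1, $\psi-[L]$ is a combination of such classes $[L(\mu)]$. So we may compute the coefficient from $\operatorname{Ind}\psi$. Lemma 2.3 gives
$$\mathbf e(\sigma h_\lambda)\sum_ju_{D,j}^k=\sum_\chi\langle\psi,\chi|_P\rangle\,\mathbf e(\sigma h_\chi)\,\frac1{|P|}\sum_{u\in P}\chi(u\nu^k)\,\overline{\dot\lambda(u\nu^k)} .$$
This is (2). ∎

## 6. The groups $G(\ell,1,n)$

Let $W=G(\ell,1,n)$ with $\ell\ge2$. Suppose $c$ equals $r/m>0$ on transpositions, with $m\ge2$ and $\gcd(r,m)=1$. The other parameters are arbitrary.

Put $\mathbf q=\mathbf e(r/m)$. For $0\le a<\ell$, put $\kappa_a=\mathbf e((a+h_a)/\ell)$, where $h_a$ belongs to the character $\zeta\mapsto\zeta^a$ of $G(\ell,1,1)$. A box in row $i$, column $j$ and component $a$ of a multipartition has *residue* $\kappa_a\mathbf q^{\,i-j}$.

By [BEG, Thm 1.2], the finite-dimensional simple modules of parabolic subgroups are, up to conjugacy,
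$$L(\lambda)\otimes L(\mathrm{triv})^{\otimes q},\qquad P=G(\ell,1,k)\times S_m^q,\qquad \dim L(\lambda)<\infty .$$
Put $p=n-k-mq$.

**Proposition 6.1.** *The Hecke algebra of this series is*
$$\Big(\mathbb C[X]\big/\textstyle\prod_a(X-\kappa_a^m)\Big)\wr S_q\ \otimes\ \mathcal H_p .$$
*Here $\mathcal H_p$ is the Ariki–Koike algebra of $G(\ell,1,p)$ with relations $(T_i-1)(T_i+\mathbf q)=0$ for $i\geq1$ and $f_\lambda(T_0)=0$, where*
$$f_\lambda(X)=\prod_{\square\text{ addable to }\lambda}(X-\operatorname{res}\square)\Big/\prod_{\square\text{ removable from }\lambda}(X-\operatorname{res}\square)$$
*is a polynomial of degree $\ell$.*

*Proof.* The stabiliser of the module in $\Gamma$ is all of $\Gamma=G(\ell,1,q)\times G(\ell,1,p)$. Hyperplanes mixing the two factors have $e_D=1$ and are removed as in Step 5. Four corank-one pairs remain, and for each we need the roots only up to a common scalar.

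We write characters as symmetric functions. For $S_m$, the class $[L(\mathrm{triv})]$ is the alternating sum of the hook characters [BEG], which is the power sum $\mathsf p_m$.

*The pair $1\subset S_2$.* Formula (2) gives the roots $1$ and $-\mathbf q$.

*The pair $S_m^2\subset S_{2m}$.* Only $\chi=(2m-j,j)$ contribute to (2). For these, $\nu$ acts by $(-1)^j$, and $h_\chi=rj(2m+1-j)/m$. The coefficient of $\chi$ in $\mathsf p_m^2$ is $1,-1,2$ for $j=0,1,m$, and zero otherwise. The corresponding values of $(-1)^j\mathbf e(h_\chi/2)$ are $1,-1,-1$. So the roots are $1$ and $-1$.

For the last two pairs, let $\theta_\mu$ be the product of the residues of $\mu$, and write $\psi=[L(\lambda)]=\sum a_\mu\mu$. Let $w_0$ be the scalar matrix $\mathbf e(1/\ell)$ in $G(\ell,1,|\mu|)$. The operator $w_0\,\mathbf e(\mathrm{eu}/\ell)$ commutes with the Cherednik algebra. By the content formula for $h_\mu$, it acts on $\Delta(\mu)$ by $\theta_\mu$ times a constant depending only on $|\mu|$.

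Consequently $a_\mu\ne0$ implies $\theta_\mu=\theta_\lambda$. Also, the eigenvalue attached to $\chi$ in (2) is a fixed multiple of $\theta_\chi/\theta_\lambda$. Finally, $\psi$ restricts to zero on proper parabolic subgroups.

*The pair $G(\ell,1,k)\subset G(\ell,1,k+1)$.* The multiplicity of a root $u$ is the number of addable boxes of residue $u$, plus $\sum a_{\lambda+\square-\square'}$ over distinct boxes $\square,\square'$ of residue $u$. For each removable $\square'$, the vanishing of the restriction of $\psi$ shows that the sum over $\square$ is $-1$. This gives $f_\lambda$.

*The pair $G(\ell,1,k)\times S_m\subset G(\ell,1,k+m)$.* Use one alphabet $Y_a$ for each component, and put $Y=\sum Y_a$. The induced class is $\sum_a\psi\,\mathsf p_m[Y_a]$. By the Murnaghan–Nakayama rule, every $\chi$ in the $a$-th term has $\theta_\chi/\theta_\lambda=(-1)^{m-1}\kappa_a^m$. That term contributes multiplicity
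$$\big\langle\psi\,\mathsf p_m[Y_a],\ s_\lambda\, s_{(m)}[Y]\big\rangle=\langle\psi,s_\lambda\rangle+\big\langle\psi,\ (\mathsf p_m[Y_a]^\perp s_\lambda)\,s_{(m)}[Y]\big\rangle=1 .$$
The last pairing vanishes because its second argument is induced from a proper parabolic subgroup. So the roots are proportional to the $\kappa_a^m$. With quadratic roots $\pm1$, the resulting Hecke algebra of $G(\ell,1,q)$ is the stated wreath product. ∎

For $W=S_n$, the algebra $A$ is semisimple [BEG], and only the first two pairs have $e_D>1$. Theorem B then gives Wilcox's equivalence $\mathcal L_P\simeq(\mathbb CS_q\otimes H_{\mathbf q}(S_p))\text{-mod}$.
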